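\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bB}{\mathbf B}
\newcommand{\bn}{\mathbf n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\we}{\mathsf e}
\newcommand{\sA}{\mathsf A}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Failure of unique continuation]{Failure of unique continuation for elliptic equations with Uhlenbeck structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

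\subjclass[2020]{Primary: 35B60, 35J62; Secondary: 35J70, 35J92, 49N60.}
\keywords{unique continuation, $\varphi$-Laplace equation, Uhlenbeck structure, general growth}

\begin{abstract}
We show that unique continuation from open sets fails for the $\varphi$-Laplace equation in every dimension $n\ge3$. Precisely, we construct an Orlicz function $\varphi$ and a nonzero entire weak solution which vanishes in a half-space. The equation is scalar, and its coefficient depends only on the modulus of the gradient. The function $\varphi$ is smooth on $(0,\infty)$ and satisfies the usual assumptions of the $C^{1,\alpha}$-regularity theory, with $t\varphi''(t)/\varphi'(t)$ arbitrarily close to $1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with unique continuation for the $\varphi$-Laplace equation
\begin{equation}\label{eq:main}
\div\left(\frac{\varphi'(|Du|)}{|Du|}Du\right)=0\quad\text{in }\ \Omega,
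\end{equation}
where $\Omega\subset\R^n$ is open and connected and $\varphi$ is an Orlicz function. The question is whether a weak solution which vanishes on a nonempty open set has to vanish identically. We answer it in the negative for all $n\ge3$.

The model case is the $p$-Laplace equation, $\varphi(t)=t^p/p$. In the plane, unique continuation for this equation is due to Alessandrini \cite{Ale87}, Bojarski and Iwaniec \cite{BI87} and Manfredi \cite{Manf88}. For $n\ge3$ and $p\ne2$ it is a well-known open problem. Granlund and Marola \cite{GM14} obtained partial results by means of a frequency function, and Mercuri \cite{Mer26} recently settled the axially symmetric case. The difficulty lies on the set $\{Du=0\}$, where the linear theory for Lipschitz coefficients (see \cite{GL86}) does not apply.

For a general $\varphi$ one speaks of \emph{Uhlenbeck structure}, after \cite{Uhl77}. The regularity theory of the $p$-Laplacian is known to rest on this structure and not on homogeneity. We refer to Lieberman \cite{Lie91} for equations, to Diening, Stroffolini and Verde \cite{DSV09} and Ok \cite{Ok26} for elliptic systems, and to Ok, Scilla and Stroffolini \cite{OSS} for parabolic systems. These papers give H\"older continuity of $Du$ across $\{Du=0\}$. They do not say whether this set can have interior points for a nonconstant elliptic solution.

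On the other hand, unique continuation is known to fail for equations which depend on the space variable. Linear counterexamples with H\"older coefficients were found by Pli\'s \cite{Pli63} and Miller \cite{Mil74}, see also \cite{Man98,KLP25}. Martio \cite{Mar88} gave quasilinear counterexamples with measurable dependence on $x$. Lu \cite{Lu26} recently adapted Miller's construction to the Monge--Amp\`ere equation with a bounded density. In all these works the coefficients or the data are functions of $n$ variables which can be fitted to the solution. In \eqref{eq:main} only one function of one variable is available, and to our knowledge no counterexample was known for any such equation. We now state our result.

\subsection{Setting of the problem and main result}

Let $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ be an $N$-function. A function $u\in W^{1,\varphi}_{\rm loc}(\Omega)$ is a \emph{weak solution} to \eqref{eq:main} if the equation holds in the sense of distributions. We measure the deviation from the Laplace equation by
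$$
\fp(t):=\frac{t\varphi''(t)}{\varphi'(t)}-1,\qquad t>0 .
$$
Thus $\fp\equiv p-2$ for the $p$-Laplacian.

\begin{theorem}\label{mainthm}
Let $\varepsilon\in(0,1)$ and $i_0\in\mathbb N$. There exist an $N$-function $\varphi\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with
\begin{equation}\label{eq:small}
\left|\Big(t\frac{\mathrm d}{\mathrm dt}\Big)^i\fp(t)\right|\le\varepsilon\qquad\text{for all }\ t>0\ \text{ and }\ 0\le i\le i_0,
\end{equation}
and a weak solution $u\in C^1(\R^3)$ to \eqref{eq:main} in $\R^3$, such that
$$
u\not\equiv0\qquad\text{and}\qquad u=0\ \text{ in }\ \{x_3\ge0\}.
$$
Moreover, $u$ is doubly periodic in $(x_1,x_2)$ and harmonic in $\{x_3<-1\}$.
\end{theorem}

Condition \eqref{eq:small} gives $|t\varphi'''(t)|\le C\varphi''(t)$, hence the H\"older condition on the Hessian which is assumed in \cite{DSV09,OSS}. Adding dummy variables and zero components, we obtain the following.

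\begin{corollary}
Let $n\ge3$, $N\ge1$ and $1<p<2<q$. There is an $N$-function $\varphi$ with $p-1\le t\varphi''(t)/\varphi'(t)\le q-1$ and $|t\varphi'''(t)|\le C\varphi''(t)$ for which the system \eqref{eq:main} has a nonzero weak solution $u:\R^n\to\R^N$ vanishing in a half-space. This map is a local minimizer of $\int\varphi(|Du|)\dd x$ and a stationary solution of the parabolic $\varphi$-Laplace system.
\end{corollary}

We remark that the dimension is optimal, since for $n=2$ the complex gradient of a solution is quasiregular (see \cite[Chapter 16]{AIM}). Nor can $Q\mapsto\varphi(|Q|)$ be smooth with positive Hessian at $Q=0$, since then \cite{GL86} applies. Theorem~\ref{mainthm} does not decide the case $\varphi(t)=t^p/p$, because our $\fp$ changes sign and has no limit as $t\to0$. It does show that unique continuation for the $p$-Laplacian cannot be deduced from the structure conditions of the regularity theory.

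Let us describe the strategy. As in \cite{Pli63,Mil74}, the solution is periodic in $x\in\R^2$ and passes through harmonic waves $e^{-|\zeta|s}\cos(\zeta\cdot x)$ whose frequencies tend to infinity at a finite height $s$. As in \cite{Lu26}, we build an approximate solution and correct it by a fixed point argument. Two mechanisms replace the freedom of $x$-dependent coefficients.

The first one moves the solution to a higher frequency. A small step in the coefficient $\varphi'(t)/t$ produces a \emph{layer}, across which the amplitudes of the waves change. In Sections~\ref{sec:three} and~\ref{sec:layers} we find three waves for which repeated layers transfer the amplitude from one wave to the other two.

The second one creates new waves and removes old ones exactly. At frequency $k$ the number of conditions to be met grows like a power of $k$. In Section~\ref{sec:control} we arrange a \emph{junction} of two waves, at which $|Du|$ has about $k^2$ saddle points. A small third wave separates their critical values. By stationary phase, an oscillation of $\varphi$ near one critical value acts like a source placed at the corresponding saddles, and these sources control all the relevant modes.

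The approximate solution is assembled in Section~\ref{sec:approx} and corrected in Section~\ref{sec:exact}.

\section{Preliminaries}

\subsection{Notation}
We write $z=(x,s)\in\R^2\times\R$ and $D=(\nabla,\partial_s)$, and we set $S_\sigma:=\{|s-\sigma|<1\}$. For a lattice $\Lambda\subset\R^2$, $\T_\Lambda$ is the torus whose characters are $e^{\ii\zeta\cdot x}$, $\zeta\in\Lambda$, and $\langle\cdot\rangle$ is the mean over it. A function has \emph{quasi-momentum} $\beta$ if its frequencies in $x$ lie in $\beta+\Lambda$. Its Sobolev norms are computed over one period. The \emph{wave} of frequency $\zeta$ is
$$
\we_\zeta(x,s):=e^{-|\zeta|s}\cos(\zeta\cdot x),
$$
and the \emph{amplitude} of $a\we_\zeta$ at height $s$ is $ae^{-|\zeta|s}$.

In nondivergence form, \eqref{eq:main} reads
\begin{equation}\label{eq:nondiv}
\Delta u+F_\fp(Du):D^2u=0,\qquad F_\fp(Q):=\fp(|Q|)\frac{Q\otimes Q}{|Q|^2}.
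\end{equation}
The function $E^{-1}u(x/k,\sigma+s/k)$ solves \eqref{eq:nondiv} with $\fp(kE\,\cdot)$ in place of $\fp$. This scaling preserves \eqref{eq:small}.

With a large frequency $k$ we always associate the parameters
\begin{equation}\label{eq:param}
\ell:=\log k,\qquad L:=k^{1/5},\qquad \theta:=\ell^{-3}L^{-1},\qquad\delta:=L^{-1/2},\qquad M:=\lceil\ell^{14}\rceil .
\end{equation}
Constants $c,C>0$ are independent of $k$, and $f\sim g$ means $cg\le f\le Cg$. Statements involving $k$ are meant for $k$ large. A quantity is \emph{polynomially bounded} if it is at most $k^C$.

\subsection{Green operators}
For $\gamma\in[\frac12,\frac32]$, let $G_\gamma$ be the right inverse of $\Delta$ which acts on the mode $e^{\ii\zeta\cdot x}$ by convolution in $s$ with
$$
-\frac{e^{-|\zeta||s|}}{2|\zeta|}\quad\text{if }\ |\zeta|\ge\gamma,\qquad\qquad-\frac{\sinh(|\zeta|s)}{|\zeta|}1_{\{s<0\}}\quad\text{if }\ |\zeta|<\gamma .
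$$
For $|\zeta|\le2$ these kernels and their first derivatives are bounded by $Ce^{-\gamma s}$. On the modes $|\zeta|>2$, Plancherel's theorem shows that $G_\gamma$ is bounded from $e^{-\gamma s}H^i$ to $e^{-\gamma s}H^{i+2}$, $i\ge-1$. The same holds on all the modes of a fixed lattice which has no vector of length $\gamma$. In every case, for $f$ supported in $S_\sigma$,
\begin{equation}\label{eq:green}
\|G_\gamma f\|_{H^{i+2}(S_s)}\le C_ie^{-\gamma(s-\sigma)}\|f\|_{H^i},
\end{equation}
uniformly in $\gamma$, the lattice and the quasi-momentum. Moreover, for $\gamma<\gamma'$ and $f$ even in $x$,
\begin{equation}\label{eq:diff}
(G_{\gamma'}-G_\gamma)f=\sum_{\gamma\le|\zeta|<\gamma'}\frac{\we_\zeta}{2|\zeta|}\int\langle f\psi_\zeta\rangle\dd s,\qquad\psi_\zeta:=e^{|\zeta|s}\cos(\zeta\cdot x).
\end{equation}

\subsection{Arithmetic facts}
We recall a consequence of the Remez inequality \cite{BG73}. If $P$ is an algebraic or trigonometric polynomial of bounded degree with a coefficient of modulus at least $1$, then on a fixed ball
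\begin{equation}\label{eq:remez}
|\{|P|<\tau\}|\le C\tau^c\qquad\text{for all }\ \tau>0.
\end{equation}
By the Borel--Cantelli lemma, almost every $g\in\R^3$ therefore has the following property: for every nonzero integer polynomial $P$ with coefficients bounded by $H$,
\begin{equation}\label{eq:generic}
|P(g)|\ge(2H)^{-C},\qquad C=C(g,\deg P).
\end{equation}
We fix a lattice $\Gamma\subset\R^2$, with a basis such that the three entries $g$ of the Gram matrix satisfy \eqref{eq:generic}. The solution will be defined on $\T_\Gamma\times\R$ and will be even in $x$.

\begin{lemma}\label{lem:sieve}
Let $\mathsf l:\Z^2\to\Z$ be a surjective homomorphism and let $m$ be an integer with $1\le|m|\le k^{10}$. Then every square of side $k^{1/2}$ contains a point of $\Z^2$ at which $\mathsf l$ is coprime to $m$.
\end{lemma}

\begin{proof}
For $e\mid m$, the points where $e$ divides $\mathsf l$ form a sublattice of index $e$. The square contains $k/e+O(k^{1/2})$ of them, with an absolute constant, as one sees by counting along lines parallel to a shortest vector. By inclusion and exclusion and the divisor bound, the number of admissible points is
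$$
k\prod_{p\mid m}(1-1/p)+O(k^{1/2+o(1)})\ge k^{1-o(1)} .\qedhere
$$
\end{proof}

\section{Interaction of three waves}\label{sec:three}

Let $d\ge4$ be an integer such that $2d-1$ is prime, and set
$$
\Lambda:=\tfrac1d\big(\Z\times\sqrt{2d-1}\,\Z\big),\qquad\xi_0:=(1,0),\qquad\xi_\pm:=\tfrac1d\big(d-1,\pm\sqrt{2d-1}\big).
$$
The only unit vectors of $\Lambda$ are $\pm\xi_j$, $j\in\{0,+,-\}$, as follows from the equation $(d-i)(d+i)=(2d-1)l^2$. None of the $\xi_j$ lies in the group generated by the other two. The lattice is generated by $\xi_0/d$ and $\xi_+$, and $\xi_-=\frac{2(d-1)}d\xi_0-\xi_+$. We denote by $\vartheta$ the angle between $\xi_0$ and $\xi_+$.

For $a=(a_0,a_+,a_-)\ne0$ we put $\phi_j:=\xi_j\cdot x$ and
\begin{gather*}
Y_a:=\sum_ja_j\cos\phi_j,\qquad W_a:=Y_a^2+|\nabla Y_a|^2,\\
R_j:=Y_a\cos\phi_j-\nabla Y_a\cdot\nabla\cos\phi_j,\qquad X_j(a):=\langle R_j\log W_a\rangle,\qquad g_j:=X_j/a_j .
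\end{gather*}
The vector field $X$ will describe the effect of a layer to first order. Since $\langle R_j\rangle=0$, the functions $g_j$ are homogeneous of degree zero. If $a_j=0$, then $\xi_j$ is not in the group generated by the frequencies of $Y_a$, so $X_j=0$. Hence $g_j$ is smooth near every $a$ with $W_a>0$.

\begin{lemma}\label{lem:three}
There exist $d$ and $r_0\in(0,\frac14]$ such that, with $R:=(2/r_0)^4$:
\begin{itemize}
\item[$(i)$] if $a_j=1$ and the other two entries of $a$ have modulus at most $r_0$, then $W_a>0$ and $g_l>g_j$ for $l\ne j$;
\item[$(ii)$] $g_+>g_0$ at $a=(1,r,r)$ for all $r\in[r_0/2,2R]$;
\item[$(iii)$] $W_{(1,r,r)}>0$ for all but finitely many $r>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $z_j:=a_je^{\ii\phi_j}$, $f:=\sum_jz_j$ and $\sigma_{jl}:=(1-\xi_j\cdot\xi_l)/2$. The addition formulas give
\begin{equation}\label{eq:WR}
\begin{aligned}
W_a&=|f|^2+\sum_{j,l}\sigma_{jl}\Re(z_jz_l-z_j\bar z_l),\\
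R_j&=\Re(fe^{\ii\phi_j})+\sum_l\sigma_{jl}\Re(z_le^{-\ii\phi_j}-z_le^{\ii\phi_j}).
\end{aligned}
\end{equation}
With $\nu:=1/(2d)$ we have $\sigma_{jl}=\nu e_{jl}+O(\nu^2)$, where $e_{jj}=0$, $e_{0\pm}=1$ and $e_{+-}=4$. In angular coordinates $(\psi,y)$ on $\T_\Lambda$,
$$
(z_0,z_+,z_-)=e^{\ii(d-1)\psi}\,(a_0e^{\ii\psi},\,a_+e^{\ii y},\,a_-e^{-\ii y}).
$$
We shall let $d\to\infty$. In this proof the constants are independent of $d$.

\textit{Step 1. (One dominant wave)} Let $a_j=1$ and let the other entries be at most $\frac14$ in modulus. Then $W_a\ge\frac14$ and $|f|\ge\frac12$. Integrating by parts in $\psi$, we see that $\langle\Re(fe^{\ii\phi_l})\log|f|^2\rangle$ is $O(\nu)$ in $C^2$ as a function of $a$. By \eqref{eq:WR}, so is $X_l$. Expanding $\log W_a$ at the point where the other two entries vanish, we find there $g_j=0$ and $g_l=2\sigma_{jl}(1-\sigma_{jl})\ge\nu$ for $l\ne j$. This proves $(i)$, with $r_0$ independent of $d$.

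\textit{Step 2. (The limit $d\to\infty$)} Let $a=(1,r,r)$ with $r\in[r_0/2,2R]$, and put $q:=\sum_{j,l}e_{jl}z_jz_l$. We claim that, uniformly in $r$,
\begin{equation}\label{eq:limit}
\nu^{-1}a_jX_j\longrightarrow\sum_le_{jl}\big\langle\Re(z_l\bar z_j)\log|f|^2\big\rangle+\frac12\Re\Big\langle\frac{q\bar z_j}f\Big\rangle .
\end{equation}
The right-hand side does not depend on $d$.

Since $|f|=|e^{\ii\psi}+2r\cos y|\ge\max\{|\sin\psi|,\,|2r|\cos y|-1|\}$, we have $|\{|f|<\tau\}|\le C\tau^{3/2}$. Thus $1/|f|$ is uniformly integrable and $\log|f|$ is bounded in $L^4$. Also $\log W_a$ is bounded in $L^4$. Indeed $C\ge W_a\ge Y_a^2$ with $Y_a=\cos d\psi+2r\cos((d-1)\psi)\cos y$, and $\int|\log|Y_a||^4\dd y\le C(1+|\log|\cos d\psi||^4)$. By \eqref{eq:WR}, up to $O(\nu)$ the left-hand side of \eqref{eq:limit} equals
$$
\frac1\nu\big\langle\Re(fz_j)\log|f|^2\big\rangle+\frac1\nu\Big\langle\Re(fz_j)\log\frac{W_a}{|f|^2}\Big\rangle+\sum_le_{jl}\big\langle\Re(z_l\bar z_j-z_lz_j)\log W_a\big\rangle .
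$$
The first mean is the real part of a Fourier coefficient of order $2(d-1)$ of a function which does not depend on $d$. As $r$ varies, the $\psi$-derivative of this function stays in a compact subset of $L^1$. So the mean is $o(\nu)$.

In the second term, the set $\{|f|<C\nu^{1/2}\}$ contributes $O(\nu^{-1/2}\nu^{9/16})$ by H\"older's inequality. Off this set, the integrand divided by $\nu$ is bounded by $C/|f|$, so we may replace the logarithm by its first order expansion. In the third term we may replace $\log W_a$ by $\log|f|^2$. After this, all the terms containing a nonzero power of $e^{2\ii(d-1)\psi}$ tend to zero by the Riemann--Lebesgue lemma. The remaining ones give \eqref{eq:limit}.

\textit{Step 3. (Evaluation)} Write $b:=2r\cos y$. Dropping the common phase, $f=e^{\ii\psi}+b$ and $q=2be^{\ii\psi}+8r^2$. We expand $\log f$ and $1/f$ in powers of $e^{\pm\ii\psi}$ and obtain the following means in $\psi$:
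$$
\begin{array}{c|cccc}
&\log|f|^2&b\cos\psi\,\log|f|^2&qe^{-\ii\psi}/(2f)&qb/(2f)\\\hline
|b|<1&0&b^2&0&b^2\\
|b|>1&2\log|b|&1&-\tan^2y&4r^2
\end{array}
$$
Hence $\lim\nu^{-1}g_0\le1$. An integration by parts in $y$ gives
$$
\langle\cos2y\,\log|f|^2\rangle=2\langle1_{\{|b|>1\}}\sin^2y\rangle\ge0 .
$$
We add \eqref{eq:limit} for $j=+$ and $j=-$ and use $g_+=g_-$. Discarding nonnegative terms,
$$
\lim\nu^{-1}g_+\ge\frac1{2r^2}\big\langle2b^21_{\{|b|<1\}}+4r^21_{\{|b|>1\}}\big\rangle\ge\big\langle\min\{4\cos^2y,2\}\big\rangle=2-\frac2\pi>1 .
$$
So $(ii)$ holds for $d$ large.

\textit{Step 4. (Zeros of $W_a$)} At a zero of $W_{(1,r,r)}$ we have $\cos((d-1)\psi)\ne0$, since otherwise $\cos d\psi=0$ as well. Hence $y\in\pi\Z$, and one of the polynomials $Z^{2d}+1\pm2r(Z^{2d-1}+Z)$ has a double root. Their discriminants are polynomials in $r$ which do not vanish at $r=0$. This proves $(iii)$.
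\end{proof}

From now on $d$, $r_0$ and $R$ are fixed.

\section{Layers}\label{sec:layers}

Let $\chi:[0,\infty)\to[0,1]$ be a smooth function of Gevrey class $2$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We consider the coefficient $\varphi'(t)/t=1+\kappa\chi(t)$ with $|\kappa|$ small, that is,
$$
\fp_\kappa(t):=\frac{\kappa t\chi'(t)}{1+\kappa\chi(t)} .
$$
Set $\bB(Q):=\chi(|Q|)Q$, so that $|D^i\bB|\le C^{i+1}(i!)^2$. In this section $\frac12\le\max_j|a_j|\le2$. We fix $s^*$ such that $|D(e^{-s}Y_a)|\le\frac14$ for $s\ge s^*$, and a smooth cut-off function $m(s)$ equal to $1$ for $s\le s^*$ and to $0$ for $s\ge s^*+1$. If $|DU|\le1$ for $s\ge s^*$, then the left-hand side of
\begin{equation}\label{eq:layer}
\Delta U+\kappa m\div\bB(DU)=0
\end{equation}
is $1+\kappa m\chi(|DU|)$ times the left-hand side of \eqref{eq:nondiv} with $\fp=\fp_\kappa$. We also fix $\gamma_0\in(\frac12,1)$ such that no vector of $\Lambda$ has length in $[\gamma_0,1)$.

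\subsection{The periodic problem}

\begin{lemma}\label{lem:cell}
For $|\kappa|$ small there is a unique $v\in e^{-\gamma_0s}H^1(\T_\Lambda\times\R)$ such that $U=e^{-s}Y_a+v$ solves \eqref{eq:layer}. The function $U$ is smooth and even in $x$, and $|DU|\le\frac12$ for $s\ge s^*$. The set $\Sigma:=\{s\le s^*+1,\ |DU|\le3\}$ has measure at most $C$, and it is bounded if $W_a>0$. For $s>s^*+1$ the coefficient of $\we_{\xi_j}$ in $U$ is
\begin{equation}\label{eq:first}
a_j'=a_j-\tfrac\kappa2\big(a_j+X_j(a)\big)+O(\kappa^2).
\end{equation}
The smallness of $\kappa$, the constant $C$ and the error term are uniform in $a$, whether or not $W_a$ has zeros.
\end{lemma}

\begin{proof}
The equation is $v=-\kappa G_{\gamma_0}[m\div\bB(DU)]$. Since $\bB$ is bounded and Lipschitz, the contraction principle gives a unique solution, and $\|e^{\gamma_0s}v\|_{H^1}\le C|\kappa|$.

We can write \eqref{eq:layer} as $\div(DU+\kappa m\bB(DU))=\kappa m'\bB_3(DU)$, which is uniformly elliptic. By the De Giorgi--Nash and Schauder estimates \cite{GT}, $U$ is smooth and $e^sDU$ is bounded in $C^\alpha$ on $\{s\le s^*+3\}$. By interpolation, $e^s|Dv|\le C(|\kappa|e^{(1-\gamma_0)s})^c$ there. For larger $s$ the function $v$ is harmonic. This gives the bound on $DU$. It also gives the boundedness of $\Sigma$, uniformly in $\kappa$ and locally uniformly in $a$, when $W_a>0$.

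At each point of $\Sigma$, either $e^{\gamma_0s}|Dv|\ge1$ or $W_a^{1/2}\le Ce^{(1-\gamma_0)s}$. Hence $|\Sigma|\le C+C\langle|\log W_a|\rangle\le C$, by \eqref{eq:remez}.

Finally, by the definition of $G_{\gamma_0}$,
$$
a_j'=a_j-\kappa\int\big\langle\bB(DU)\cdot D(me^s\cos\phi_j)\big\rangle\dd s .
$$
Replacing $U$ by $e^{-s}Y_a$ changes the integral by $O(\kappa)$, because $\gamma_0<1$. The integrand then becomes $-m\chi(e^{-s}W_a^{1/2})R_j-m'Y_a\cos\phi_j$. Since $\int m\chi(e^{-s}W_a^{1/2})\dd s=\text{const}-\frac12\log W_a$ and $\langle R_j\rangle=0$, we obtain \eqref{eq:first}.
\end{proof}

In the rest of this section $a$ ranges over a compact set on which $W_a>0$. This set will consist of the sets in Lemma~\ref{lem:three}$(i)$ and of small neighborhoods of finitely many vectors with positive entries. We fix a long bounded interval $I$ which contains the projection of $\Sigma$ in its interior, and we put $b:=D\bB(DU)$.

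\begin{lemma}\label{lem:linear}
Let $|\kappa|$ be small, independently of the compact set, and let $i\ge2$. For all $\gamma\in[\frac12,\frac32]$ and $\beta\in\R^2$, the equation
\begin{equation}\label{eq:lin}
V+\kappa G_\gamma[m\div(bDV)]=V_0
\end{equation}
is uniquely solvable among the functions of quasi-momentum $\beta$ in $H^i(\{s\in I\})$. Moreover $\|V\|_{H^i}\le C\|V_0\|_{H^i}$, with $C$ independent of $a$, $\beta$ and $\gamma$.
\end{lemma}

\begin{proof}
The equation is equivalent to
$$
P+\kappa1_\Sigma DG_\gamma[m\div(bP)]=1_\Sigma DV_0,\qquad P=1_\Sigma DV .
$$
Consider $P\mapsto1_\Sigma DG_\gamma[m\div P]$ on $L^2(\Sigma;e^{2\gamma s}\mathrm dz)$. The modes $|\zeta|>2$ give a bounded operator. There are boundedly many other modes. After conjugation by $e^{\gamma s}$, they give a bounded operator which is local in $s$, plus an integral operator with bounded kernel. So the norm is at most $C(1+|\Sigma|)\le C$, and a Neumann series yields
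\begin{equation}\label{eq:neumann}
\|e^{\gamma s}DV\|_{L^2(\Sigma)}\le2\|e^{\gamma s}DV_0\|_{L^2(\Sigma)} .
\end{equation}
The function $V-V_0$ is defined for all $s$. It solves a uniformly elliptic equation with smooth coefficients and right-hand side $-\kappa m\div(bDV_0)$. Interior estimates give the bound in $H^i$.
\end{proof}

Now let $\Lambda'$ be the image of $\Lambda$ under a linear map close to the identity, and keep the names $\xi_j$ for the images of the three vectors. By Lemma~\ref{lem:linear} with $\gamma=\gamma_0$ and the implicit function theorem, $U$ extends to a solution $U=\sum_ja_j\we_{\xi_j}+v$ of \eqref{eq:layer} on $\T_{\Lambda'}\times\R$, with $v=-\kappa G_{\gamma_0}[1_Im\div\bB(DU)]$. More precisely, if $\Lambda'$ is $O(\theta)$-close to $\Lambda$, as we assume from now on, then $U$ solves \eqref{eq:layer} for $s\ge-L$. Indeed $\theta L\to0$, so $|DU|\ge\max\{ce^{-s},\frac52\}$ between $-L$ and $I$.

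The solution depends smoothly on $(\kappa,a,\Lambda')$. Lemma~\ref{lem:linear} remains valid for it, since $mb$ is still supported in the image of $\Sigma$. If $a_j=0$, then by uniqueness the frequencies of $U$ lie in the group generated by the other two vectors. Therefore
$$
a_j'=a_jT_j,\qquad\text{with }\ T_j=T_j(\kappa,a,\Lambda')\ \text{ smooth}.
$$
By \eqref{eq:first} and smoothness in $(\kappa,a)$, on the sets of Lemma~\ref{lem:three}$(i)$ we have
\begin{equation}\label{eq:Tj}
T_j(\kappa,a,\Lambda)=1-\tfrac\kappa2\big(1+g_j(a)\big)+O(\kappa^2).
\end{equation}

\subsection{Passage of small waves}
Let $w\in\R^2$ with $|w|=1+O(\theta)$. We solve \eqref{eq:lin} with $\gamma=1-\delta$ and $V_0=e^{-|w|s+\ii w\cdot x}$, and we denote by $T_w$ the coefficient of $V_0$ in $V$ for $s>s^*+1$. It is real, because $U$ is real and even.

\begin{lemma}\label{lem:transmission}
We have $\frac12\le T_w\le2$. Moreover, there is a continuous even function $\tau_\kappa$ with the following property. If $a_j=1$ and the other entries of $a$ are at most $\rho\le r_0$ in modulus, then
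$$
T_w=\tau_\kappa(\angle(w,\xi_j))+O(\rho)+o(1)\qquad\text{as }\ k\to\infty .
$$
The same formula with $w=\xi_l$ holds for each $T_l$, including $l=j$.
\end{lemma}

\begin{proof}
Up to a bounded factor, $T_w-1$ equals $\kappa\int\langle bDV\cdot D(me^{|w|s-\ii w\cdot x})\rangle\dd s$. By \eqref{eq:neumann} this is at most $C|\kappa||\Sigma|$, which proves the first assertion.

By Lemma~\ref{lem:linear}, $T_w$ is uniformly Lipschitz in $a$, so we may assume $\rho=0$. Then $U$ depends only on $(\xi_j\cdot x,s)$ and changes sign over half a period. Hence $V$ has its frequencies in $w+2\Z\xi_j$. All of these have length greater than $1-\delta$, so on them $G_{1-\delta}$ is given by the decaying kernel. It follows that $T_w$ is a continuous function of $(\xi_j,w)$, invariant under rotations and reflections. Its restriction to unit vectors defines $\tau_\kappa$.

For $l\ne j$ the real part of the solution with $w=\xi_l$ is $\partial U/\partial a_l$, so $T_w=T_l$. For $w=\xi_j$ of length one the solution is $V=-\partial_sU-\ii\xi_j\cdot\nabla U$, by translation invariance of \eqref{eq:nondiv}. So $T_j=\tau_\kappa(0)$ in this case.
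\end{proof}

We shall need to pass four small waves through a layer with very high accuracy. Let $w_1,\dots,w_4$ have length $1+O(\theta)$, and write $\bn\cdot w:=\sum n_lw_l$ and $|\bn|:=\sum|n_l|$ for $\bn\in\Z^4$. We assume that
\begin{equation}\label{eq:nonres}
\big||\zeta+\bn\cdot w|-1\big|>\delta\qquad\text{for }\ \zeta\in\Lambda',\ |\bn|\le M,
\end{equation}
except in the trivial cases $(\zeta,\bn)=(\pm\xi_j,0)$ and $\zeta=0$, $|\bn|=1$.

\begin{lemma}\label{lem:layer}
Assume \eqref{eq:nonres} and let $t\in\R^4$ with $|t|\le k^{-2}$. There is a smooth real function $\bar U$, even in $x$ and with frequencies in $\Lambda'+\sum_l\Z w_l$, such that:
\begin{itemize}
\item[$(i)$] $\bar U=\sum a_j\we_{\xi_j}+\sum t_l\we_{w_l}$ for $s\le-L/4$, and $\bar U=\sum\bar a_j\we_{\xi_j}+\sum\bar t_l\we_{w_l}$ for $s\ge L/4$. The numbers $\bar a_j,\bar t_l$ are continuous in $(a,t)$, and
$$
\bar a_j=a_j\big(T_j+O(1/k)\big),\qquad\bar t_l=t_l\big(T_{w_l}+O(1/k)\big).
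$$
\item[$(ii)$] On $\{|s|\le L/3\}$,
$$
\|e^s(\bar U-U)\|_{C^6}\le C(|t|+e^{-M}),\qquad\big\|e^s\big(\Delta\bar U+F_{\fp_\kappa}(D\bar U):D^2\bar U\big)\big\|_{C^4}\le Ce^{-M}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Consider families $V=(V_\bn)_{\bn\in\Z^4}$, where $V_\bn$ has quasi-momentum $\bn\cdot w$, with the norm $\sum e^{|\bn|}\|V_\bn\|_{H^{10}(\{s\in I\})}$. They form a Banach algebra under convolution in $\bn$, and the same is true with $H^9$. Let $V^{\rm in}$ be the family which represents $\sum t_l\we_{w_l}$ and is supported on $|\bn|=1$. We solve
$$
V+\kappa G_{1-\delta}\Big[m\div\sum_{i=1}^M\frac1{i!}D^i\bB(DU)[DV]^i\Big]=V^{\rm in}.
$$
The linear part is invertible by Lemma~\ref{lem:linear}. By the Gevrey bounds, the $i$-th coefficient has norm at most $(CM)^{i+20}$. So the contraction principle gives a solution of norm $O(|t|)$. Its difference from the solution of the linear equation is Lipschitz in $(a,t)$, with constant $M^Ck^{-2}\le1/k$.

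If $t_l=0$, then $V_\bn=0$ whenever $n_l\ne0$. If $a_j=0$, then the component $\bn=0$ does not contain the frequency $\xi_j$. Hence the coefficients of the seven waves for $s>s^*+1$, read from $U$ and the components $|\bn|\le1$, have the form stated in $(i)$.

The function $U+\sum_{|\bn|\le M}V_\bn$ solves \eqref{eq:layer} in $\{|s|\le L\}$ up to an error supported in $\{s\in I\}$. The discarded components and the Taylor remainder show that this error is $O(e^{-M})$ in $C^4$. Below $I$ the function differs from the incoming sum of waves by $O(e^{-(1-\delta)s})$. By \eqref{eq:nonres}, above $I$ it differs from the outgoing sum by $O(e^{-(1+\delta)s})$. We cut off these differences in $\{L/5\le|s|\le L/4\}$. Since $\delta L/5\ge M$, the resulting function $\bar U$ has all the stated properties.
\end{proof}

\section{Control by critical values}\label{sec:control}

In this section we work on the torus of the lattice $k^{-1}\Gamma$, which has area $\sim k^2$. Let $\eta_1,\eta_2,\eta_3\in k^{-1}\Gamma$ satisfy
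$$
|\eta_1|=1,\qquad\lambda:=|\eta_2|,\qquad1-\lambda\sim\theta,\qquad1-|\eta_3|\sim\theta .
$$
We assume that the angle between $\eta_1$ and $\eta_2$ tends to a fixed number in $(0,\pi/2)$ as $k\to\infty$, and we denote its cosine by $\varrho$. We also assume that
\begin{equation}\label{eq:arith}
\begin{gathered}
\eta_1,\ \eta_2,\ \eta_1+\eta_2,\ \eta_1-\eta_2\ \text{ are primitive vectors of the lattice},\\
\eta_1+\eta_2,\ \eta_1-\eta_2,\ \eta_3-\eta_1\ \text{ generate the lattice}.
\end{gathered}
\end{equation}
A \emph{junction} is the harmonic function
$$
U_0:=u_0+t\we_{\eta_3},\qquad u_0:=\lambda\we_{\eta_1}-\lambda^{-1}\we_{\eta_2},\qquad t:=k^{-C_*}.
$$
Put $\tau_*:=(1-\lambda)^2$ and $\mathcal B:=\{\zeta\in k^{-1}\Gamma:1-\delta\le|\zeta|<1+\delta\}$. For $h\in C_c^\infty(\tau_*/2,2\tau_*)$ we define
$$
\mathcal Ch:=1_{\{|s|<L\}}\div\big(h(|DU_0|^2)DU_0\big).
$$
For $|s|<L$ this equals $F_\fp(DU_0):D^2U_0$ with $\fp(r)=2r^2h'(r^2)$. Since
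\begin{equation}\label{eq:below}
|DU_0|\ge c\theta e^{-s}\quad\text{for }\ s\le-2,
\end{equation}
and $|DU_0|\le Ce^{-s}$ for $|s|<L$, the function $\mathcal Ch$ is supported in $\{-C\le s\le C\ell\}$.

\begin{proposition}\label{prop:control}
Let the constant $C_*$ be sufficiently large. For every real even family $b=(b_\zeta)_{\zeta\in\mathcal B}$ there is a real $h\in C_c^\infty(\tau_*/2,2\tau_*)$, depending linearly on $b$, such that
$$
(G_{1+\delta}-G_{1-\delta})\mathcal Ch=\sum_{\zeta\in\mathcal B}b_\zeta\we_\zeta\qquad\text{and}\qquad\|h\|_{C^i}\le k^{C_i}|b|\quad\text{for every }\ i .
$$
\end{proposition}

Before the proof we recall the method of stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hor}. Let $\Phi$ be a real phase in three variables whose only critical point on the support of $\sA$ is a nondegenerate point $z_0$. Then
\begin{equation}\label{eq:sp}
\int e^{\ii\omega(\Phi-\Phi(z_0))}\sA\dd z=c_0\,\omega^{-3/2}\sum_{j=0}^3\Big(\frac\ii\omega\Big)^j\mathcal M_j\sA+O(\omega^{-11/2}),
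\end{equation}
where $c_0$ is independent of $\omega$ and $\sA$, $|c_0|=(2\pi)^{3/2}|\det D^2\Phi(z_0)|^{-1/2}$, and
$$
\mathcal M_j\sA=\sum_{l=0}^{2j}\frac{(-1)^l}{2^{j+l}\,l!\,(j+l)!}\,(\Phi^{ab}\partial_a\partial_b)^{j+l}(\mathsf R^l\sA)(z_0).
$$
Here $(\Phi^{ab})$ is the inverse of $D^2\Phi(z_0)$, repeated indices are summed, and $\mathsf R$ is $\Phi$ minus its second order Taylor polynomial. The proof of \eqref{eq:sp} gives an error constant which is polynomial in the volume of the support, in finitely many derivatives of $\Phi$ and $\sA$, and in the supremum of $\min\{1,|z-z_0|\}/|D\Phi(z)|$. Several critical points contribute additively.

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Unless stated otherwise, the exponents $C$ below are independent of $C_*$.

\textit{Step 1. (Critical points)} Set $\phi_l:=\eta_l\cdot x$, $r_1:=\lambda e^{-s}$ and $r_2:=e^{-\lambda s}$. Then
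\begin{gather*}
\Phi_0:=|Du_0|^2=r_1^2+r_2^2-2r_1r_2Q,\\
Q:=\cos\phi_1\cos\phi_2+\varrho\sin\phi_1\sin\phi_2=\tfrac{1+\varrho}2\cos(\phi_1-\phi_2)+\tfrac{1-\varrho}2\cos(\phi_1+\phi_2).
\end{gather*}
The function $Q$ is a Morse function with critical values $\pm1,\pm\varrho$. It equals $1$ exactly on the finite group $Z:=\{x:\phi_1\pm\phi_2\in2\pi\Z\}$, which has $O(k^2)$ elements. Over the other critical points of $Q$ we have $|\partial_s\Phi_0|\ge cr_1r_2$. Over $Z$ we have $\Phi_0=(r_2-r_1)^2$ and $\partial_s\Phi_0=2(r_2-r_1)(r_1-\lambda r_2)$. Consequently
$$
|D\Phi_0|\ge k^{-C}\min\{1,\dist(z,Z\times\{0\})\}\quad\text{on }\ \{|s|<L,\ \tau_*/3\le\Phi_0\le3\tau_*\}.
$$
The points of $Z\times\{0\}$ are critical, with value $\tau_*$. The Hessian there is block diagonal, and $\partial_s^2\Phi_0=-2\lambda\tau_*$.

For $C_*$ large, $\Phi:=|DU_0|^2$ therefore has one critical point within distance $k^Ct$ of each point $(x,0)$, $x\in Z$, and it satisfies the corresponding lower bound for the gradient. Since $\sin\phi_1=0$ on $Z$, the critical values are
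$$
\tau_x=\tau_*-2t(1-\lambda)|\eta_3|\cos\big((\eta_3-\eta_1)\cdot x\big)+O(k^Ct^2).
$$
By \eqref{eq:arith}, the character $e^{\ii(\eta_3-\eta_1)\cdot x}$ is injective on $Z$. Hence $|\tau_x-\tau_{x'}|\ge tk^{-5}$ unless $x'=\pm x$, while $\tau_{-x}=\tau_x$.

\textit{Step 2. (Localization)} Let $m_j(\zeta):=\mathcal M_j(Du_0\cdot D\psi_\zeta)$, computed for the phase $\Phi_0$ at the origin. Translation by $x\in Z$ multiplies $u_0$ by $\pm1$, and $u_0$ is even in the horizontal variable. So the same quantity at $(x,0)$ is $\pm m_j(\zeta)\cos(\zeta\cdot x)$, with a sign independent of $\zeta$.

Let $\chi_x$ be a cut-off function of width $tk^{-6}$ which equals $1$ near $\tau_x$. We apply \eqref{eq:sp} to the amplitude $\chi_x(\Phi)DU_0\cdot D\psi_\zeta$ with the four parameters $\omega,2\omega,3\omega,4\omega$. Here $\omega$ is a large power of $k$, depending on $C_*$. Only the critical points near $(\pm x,0)$ contribute, and they contribute equally. We solve the resulting Vandermonde system and take real parts. This gives real functions $h_{x,j}$, polynomially bounded in every $C^i$ (with exponents depending on $C_*$), such that
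\begin{equation}\label{eq:hxj}
\int_{\{|s|<L\}}h_{x,j}(\Phi)\,DU_0\cdot D\psi_\zeta\dd z=m_j(\zeta)\cos(\zeta\cdot x)+O(k^Ct)
\end{equation}
for $x\in Z$, $0\le j\le3$ and $\zeta\in\mathcal B$.

We claim that for all real even families $b$,
\begin{equation}\label{eq:obs}
\frac1{|Z|}\sum_{x\in Z}\sum_{j=0}^3\Big|\sum_{\zeta\in\mathcal B}b_\zeta m_j(\zeta)\cos(\zeta\cdot x)\Big|^2\ge k^{-C}|b|^2 .
\end{equation}
If $C_*$ is large, such a bound then also holds for the matrix on the left of \eqref{eq:hxj}. Its transpose thus has a polynomially bounded right inverse on even families. By \eqref{eq:diff} and an integration by parts, this proves the proposition.

It remains to prove \eqref{eq:obs}. Let $\Lambda_0$ be the lattice generated by $\eta_1\pm\eta_2$. By Parseval's identity on $Z$, the left-hand side of \eqref{eq:obs} equals
$$
\sum_{\mathcal F}\sum_{j=0}^3\Big|\sum_{\zeta\in\mathcal F\cap\mathcal B}b_\zeta m_j(\zeta)\Big|^2,
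$$
where $\mathcal F$ runs over the cosets of $\Lambda_0$. Let $\zeta_1,\dots,\zeta_J$ be the elements of $\mathcal F\cap\mathcal B$, listing only one of $\pm\zeta$ if both occur. The numbers $m_j(\zeta)$ are polynomially bounded and even in $\zeta$. So it suffices to show that
\begin{equation}\label{eq:det}
J\le4\qquad\text{and}\qquad\big|\det\big(m_{j-1}(\zeta_i)\big)_{1\le i,j\le J}\big|\ge k^{-C}.
\end{equation}

\textit{Step 3. (The cosets)} Write $\zeta=n_1\eta_1+n_2\eta_2$ with $n_1,n_2\in\mathbb Q$, and set $\pi(\zeta):=n_1n_2$. The coset of $\eta_1$ meets $\mathcal B$ in $\{\pm\eta_1,\pm\eta_2\}$. We show that for every other coset $J\le4$, and that the numbers $\pi(\zeta_i)$ are nonzero and distinct.

They are nonzero because $\eta_1$ and $\eta_2$ are primitive. The lattice $\Lambda_0$ is asymptotically rectangular, with diagonal $2$. Its vectors of length at most $2+o(1)$ are multiples of $\eta_1-\eta_2$, or $\pm(\eta_1+\eta_2)$, $\pm2\eta_1$, $\pm2\eta_2$.

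Suppose that one of the last six vectors is a difference of two points of $\mathcal F\cap\mathcal B$. Then $\mathcal F\cap\mathcal B\subset\{\pm\eta_1+\beta,\pm\eta_2+\beta\}$ for a lattice vector $\beta=\beta_1\eta_1+\beta_2\eta_2$ with $0<|\beta|=o(1)$. By \eqref{eq:arith}, $\beta$ is parallel to none of $\eta_1$, $\eta_2$, $\eta_1\pm\eta_2$. So the four values $\beta_1\beta_2\pm\beta_2$, $\beta_1\beta_2\pm\beta_1$ of $\pi$ are distinct.

Otherwise $\mathcal F\cap\mathcal B$ lies on a line. As its points are uniformly separated and $\delta\to0$, there are at most two of them, $\zeta$ and $\zeta'=\zeta+l(\eta_1-\eta_2)$. The equality $\pi(\zeta)=\pi(\zeta')$ means that $\zeta+\zeta'$ is parallel to $\eta_1+\eta_2$. By primitivity, $\zeta+\zeta'$ is then $0$ or $\pm(\eta_1+\eta_2)$. In the first case $J=1$. In the second case the lengths force $|l|=1$, and $\mathcal F$ is the coset of $\eta_1$.

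\textit{Step 4. (Proof of \eqref{eq:det} for the other cosets)} With $\mu:=|\zeta|$ we have $\mu^2=n_1^2+\lambda^2n_2^2+2\lambda\varrho n_1n_2$ and $Du_0\cdot D\psi_\zeta=e^{\mu s}(\mu\sA'+\sA'')$, where
\begin{align*}
\sA'&=(r_2\cos\phi_2-r_1\cos\phi_1)\cos(n_1\phi_1+n_2\phi_2),\\
\sA''&=\big(r_1(n_1+\lambda\varrho n_2)\sin\phi_1-r_2(\varrho n_1+\lambda n_2)\sin\phi_2\big)\sin(n_1\phi_1+n_2\phi_2).
\end{align*}
The operators $\mathcal M_j$ are invariant under linear changes of variables, so we compute them in $(\phi_1,\phi_2,s)$. Then $m_j(\zeta)$ is a fixed rational polynomial in $\lambda,\varrho,n_1,n_2,\mu$, divided by a power of $\lambda(1-\lambda)(1-\varrho^2)$.

We keep the rational coordinates of the $\zeta_i$ fixed and regard $\lambda,\varrho$ as free variables. Take $\lambda=\frac12$, let $\varrho\to+\infty$, and substitute $\phi_l=y_l/\sqrt\varrho$. The phase converges to $(r_2-r_1)^2-2r_1r_2y_1y_2$, which is nondegenerate at the origin. The functions $\sA'$ and $\sA''$ converge as well. Hence $m_j$ is a polynomial in $\mu$ of degree $2j+1$ with bounded coefficients. Its leading coefficient is $(1-\lambda)(-4\lambda\tau_*)^{-j}/j!$. Since $\mu_i^2/(2\lambda\varrho)\to\pi(\zeta_i)$, for any choice of the square roots $\mu_i$ the determinant in \eqref{eq:det} is asymptotic to a nonzero constant times
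$$
\prod_i\mu_i\prod_{i<i'}(\mu_{i'}^2-\mu_i^2).
$$
By Step 3 it is nonzero for large $\varrho$.

Clear the denominators of the determinant and multiply over all the sign choices $\pm\mu_i$. We obtain a polynomial $\mathcal N(\lambda,\varrho)$, which is nonzero by the above. The product $\mathcal N(\lambda,\varrho)\mathcal N(-\lambda,-\varrho)$, times an even power of $\lambda$, is a nonzero polynomial in
$$
\lambda^2=\frac{|\eta_2|^2}{|\eta_1|^2}\qquad\text{and}\qquad\lambda\varrho=\frac{\eta_1\cdot\eta_2}{|\eta_1|^2}.
$$
The three inner products of $k\eta_1$ and $k\eta_2$ are independent integer linear forms in the Gram matrix $g$ of $\Gamma$. Their coefficients, and the denominators of the coordinates of the $\zeta_i$, are $O(k^2)$. Thus, after multiplication by a polynomially bounded factor, our product is the value at $g$ of a nonzero integer polynomial of bounded degree with polynomially bounded coefficients. By \eqref{eq:generic} its modulus is at least $k^{-C}$. At the actual values of $\lambda$ and $\varrho$ all the factors of the product are bounded, and \eqref{eq:det} follows.

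\textit{Step 5. (Proof of \eqref{eq:det} for the coset of $\eta_1$)} Here $J=2$. With $\tilde Q:=\cos\phi_1\cos\phi_2-\varrho\sin\phi_1\sin\phi_2$,
$$
Du_0\cdot D\psi_{\eta_1}=e^{(1-\lambda)s}\tilde Q-\lambda\cos2\phi_1,\qquad\lambda^{-1}Du_0\cdot D\psi_{\eta_2}=\cos2\phi_2-\lambda e^{-(1-\lambda)s}\tilde Q .
$$
Both equal $1-\lambda$ at the origin. For their difference $\sA$ and the phase $\Phi=\Phi_0$ we therefore have
$$
2\mathcal M_1\sA=\Phi^{ab}\sA_{ab}-\Phi^{ab}\Phi_{abe}\Phi^{ef}\sA_f .
$$
At the origin, $\sA_\phi=0$, $\sA_s=\tau_*$, $\sA_{ss}=(1+\lambda)\tau_*$, $\Phi_{ss}=-2\lambda\tau_*$, $\Phi_{abs}=-(1+\lambda)\Phi_{ab}$, and
$$
\Phi_{\phi\phi}=2\lambda\begin{pmatrix}1&-\varrho\\-\varrho&1\end{pmatrix},\qquad\sA_{\phi\phi}=\begin{pmatrix}4\lambda&0\\0&4\end{pmatrix}-(1+\lambda)\begin{pmatrix}1&\varrho\\\varrho&1\end{pmatrix}.
$$
Hence $2\mathcal M_1\sA=\frac{1+\lambda}\lambda\big(1-\frac12-\frac32\big)=-\frac{1+\lambda}\lambda$. So the determinant has modulus $(1-\lambda^2)/2\sim\theta$. This concludes the proof.
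\end{proof}

\section{The approximate solution}\label{sec:approx}

\subsection{Choice of the constants}
We first follow the three amplitudes, up to a common factor, under the maps $a\mapsto a'$ of Lemma~\ref{lem:cell}. Before each map we normalize the largest entry to $1$. By reflection symmetry these maps preserve the family $(1,r,r)$. We fix a small $\kappa_0>0$, depending on $\varepsilon$ and $i_0$, and define a \emph{reference orbit} in four parts.

\emph{Growth.} Let $\kappa=-\kappa_0$. By \eqref{eq:Tj} and Lemma~\ref{lem:three}$(i)$, a ratio $r\le r_0$ is multiplied by a factor between $1+c\kappa_0$ and $1+C\kappa_0$. So there is a backward orbit which ends at $r=r_0/2$ and tends to $0$ geometrically.

\emph{Exchange.} By \eqref{eq:first} and Lemma~\ref{lem:three}$(ii)$, for $r\in[r_0/2,R]$ the choices $\kappa=-\kappa_0$ and $\kappa=-2\kappa_0$ both increase $r$ by an amount $\sim\kappa_0$. The two outcomes differ by an amount $\sim\kappa_0$. For $\kappa_0$ small, one of them therefore avoids the finite set in Lemma~\ref{lem:three}$(iii)$. In finitely many steps, all with $W_a>0$, we reach some $r\in[R,2R]$.

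\emph{Pause.} With $S:=\log(2/r_0)$, we multiply $(a_0,a_+,a_-)$ by $(e^{3S},1,e^{-S})$. Then $a_0/a_+$ and $a_-/a_+$ are at most $r_0/2$.

\emph{Decay.} We iterate the map with $\kappa=\kappa_0$. By Lemma~\ref{lem:three}$(i)$, both ratios tend to $0$ geometrically.

By \eqref{eq:Tj} and Lemmas~\ref{lem:three} and~\ref{lem:transmission}, the rates
$$
\mu_1:=\log\frac{\tau_{-\kappa_0}(\vartheta)}{\tau_{-\kappa_0}(0)},\qquad\mu_2:=\log\frac{\tau_{\kappa_0}(0)}{\tau_{\kappa_0}(\vartheta)}
$$
are positive. We set $\varepsilon_0:=\min\{\mu_1,\mu_2\}/20$.

Next we choose two small angles $\alpha\ne\beta$. We require that $\log\tau_{\pm\kappa_0}$ vary by less than $\varepsilon_0/20$ within distance $|\alpha|+|\beta|$ of $0$ and of $\vartheta$. Identifying $\R^2$ with $\mathbb C$, we also require that the numbers
$$
P:=\zeta+n_1e^{\ii\alpha}+n_2e^{\ii\beta}+n_3e^{\ii(\vartheta+\beta-\alpha)}+n_4e^{\ii(\vartheta-\alpha)},\qquad\zeta\in\Lambda,\ \bn\in\Z^4,
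$$
satisfy, apart from the trivial cases listed after \eqref{eq:nonres},
\begin{equation}\label{eq:dioph}
\big||P|-1\big|\ge c(1+|\bn|)^{-C}.
\end{equation}
This holds for almost every $(\alpha,\beta)$. It is clear if at most one of the five terms is nonzero. Otherwise we note that the five terms are distinct monomials in $(e^{\ii\alpha},e^{\ii\beta})$. The two nonzero terms which are extreme in lexicographic order give a coefficient of modulus at least $c$ in the trigonometric polynomial $|P|^2-1$. Only $|\zeta|\le|\bn|+2$ matters, so \eqref{eq:remez} and the Borel--Cantelli lemma apply.

Finally we fix $C_*$ as in Proposition~\ref{prop:control}, and a large initial frequency.

\subsection{Choice of the frequencies}
We define triples $\eta_1^j,\eta_2^j,\eta_3^j\in\Gamma$, $j\ge0$, recursively, and put $k_j:=|\eta_1^j|$. We omit the index $j$ and use a prime for $j+1$. Set
$$
\xi_0:=\eta_3,\qquad\xi_+:=\eta_1',\qquad\xi_-:=\tfrac{2(d-1)}d\xi_0-\xi_+ .
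$$
Up to errors $O(k^{1/2})$ in the vectors, we prescribe the lengths
\begin{equation}\label{eq:lengths}
|\eta_2|=k(1-\theta),\quad|\eta_3|=k(1-2\theta),\quad|\xi_+|=k(1+\theta),\quad|\xi_-|=k(1+2\theta),
\end{equation}
and the angles $\alpha$ and $\beta$ from $\eta_3$ to $\eta_1$ and to $\eta_2$. The last two lengths determine the angle from $\xi_0$ to $\xi_+$, which we take to be $\vartheta+O(\theta)$.

The allowed errors suffice to ensure \eqref{eq:arith} and $\eta_3\in2d\Gamma$. Write $\eta_l=(p_l,q_l)$, $l=1,2$, in the basis of $\Gamma$. By Lemma~\ref{lem:sieve} we choose $p_1,p_2$ coprime with $|p_1|\ge2$. We then choose $(q_1,q_2)$ such that $\mathsf d:=\det(\eta_1,\eta_2)$ is coprime to $2dp_1p_2(p_1^2-p_2^2)$. A common divisor of the coordinates of $\eta_1$, $\eta_2$ or $\eta_1\pm\eta_2$ divides both of these integers, so the four vectors are primitive. Next we choose $\eta_3=2d\eta$ with $\det(\eta_1-\eta_2,\eta)$ coprime to $\mathsf d$. The map $\det(\eta_1-\eta_2,\cdot)$ identifies $\Gamma/\Z(\eta_1-\eta_2)$ with $\Z$. It sends $\eta_1+\eta_2$ and $\eta_3-\eta_1$ to the coprime integers $2\mathsf d$ and $2d\det(\eta_1-\eta_2,\eta)-\mathsf d$. This gives \eqref{eq:arith}.

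After a rotation and division by $k$, the sublattice of $\Gamma$ generated by $\xi_0/d$ and $\xi_+$ is a lattice $\Lambda'$ which is $O(\theta)$-close to $\Lambda$. The rescaled vectors $(w_1,\dots,w_4):=(\eta_1,\eta_2,\eta_2',\eta_3')$ satisfy \eqref{eq:nonres}, by \eqref{eq:dioph} and because $\delta+M\theta=o(M^{-C})$.

\subsection{The cycles}
From now on, in the region $s_j\le s\le s_{j+1}$ and near it, all lengths, derivatives and integrals are computed in the variables $k_jz$, and the parameters \eqref{eq:param} refer to $k=k_j$. For $s<s_0$ we use $k_0$. Consecutive scales differ by a factor $1+O(\theta)$.

\begin{proposition}\label{prop:approx}
There are heights $s_0<s_1<\dots$ with a finite limit $s_\infty$, finitely many heights of layers in each interval $(s_j,s_{j+1})$, a function $E(s)>0$, and a smooth even function $U$ on $\T_\Gamma\times(-\infty,s_\infty)$ with the following properties.
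\begin{itemize}
\item[$(i)$] We have $s_{j+1}-s_j\sim\ell^5L$, and all the above heights are at distance at least $L$ from one another. Moreover $|D^iU|\le CE$ for $i\le6$, and for $s,\sigma\in[s_j,s_{j+1}]$,
$$
|\log E(s)-\log E(\sigma)+s-\sigma|\le C(1+|s-\sigma|/L).
$$
\item[$(ii)$] Within distance $L/3$ of a layer $\sigma$, $U(x,\sigma+s)/E(\sigma)$ is a function $\bar U$ from Lemma~\ref{lem:layer}, with $|\kappa|\le2\kappa_0$ and $|t|\le e^{-c\ell^2}$.
\item[$(iii)$] Within distance $L/3$ of $s_j$, $U(x,s_j+s)/E(s_j)=U_0+O(e^{-c\ell^2-s})$ in $C^6$, where $U_0$ is the junction of the $j$-th triple. There $\Delta U$ is supported in $S_{s_j}$.
\item[$(iv)$] Elsewhere $U$ is harmonic. Below $S_{s_0}$ it is exactly the first junction.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that we have reached a junction at $s_j$. We describe the next cycle, which involves the seven waves of frequencies $\xi_0,\xi_\pm,w_1,\dots,w_4$. Let $N:=\lceil\ell^2\rceil$. By the \emph{size} of a wave we mean $N^{-1}$ times the logarithm of the modulus of its amplitude, relative to the largest amplitude.

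\textit{Step 1. (Leaving the junction)} We continue harmonically over the distance $T:=\varepsilon_0N/\theta$. By \eqref{eq:lengths}, $\eta_3=\xi_0$ is then dominant, and $\eta_1,\eta_2$ have size at most $-\varepsilon_0+o(1)$. At this height we prescribe four new waves. The relative amplitudes of $\xi_\pm$ are those of the reference orbit $N$ steps before the end of its growth part. Their size is $-\mu_1+o(1)$. We give $\eta_2'$ a negative amplitude of size $-\mu_1-\varepsilon_0$. We give $\eta_3'$ a positive amplitude of size $-\mu_1-y\varepsilon_0$, where $y\in[1,3]$ is a parameter. Continued harmonically back to $s_j$, the new waves have size at most $-\mu_1+5\varepsilon_0<0$. We switch them on by a cut-off function in $S_{s_j}$.

\textit{Step 2. (The layers)} We place layers at mutual distance $L$, with the values of $\kappa$ of the reference orbit. There are $N$ layers of growth, followed by the layers of the exchange. Then comes a harmonic stretch of length $S/\theta$, which by \eqref{eq:lengths} realizes the pause up to factors $1+o(1)$. It is followed by $N$ layers of decay. At each layer we normalize the largest amplitude and use Lemma~\ref{lem:layer}.

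We check by induction that the lemma applies. In the coordinates $\log(a_\pm/a_0)$, each step differs from the reference step by $O(\theta L)=O(\ell^{-3})$. Near the reference orbit, the Lipschitz constant of a step of growth or decay is $1+O(\rho)$, where $\rho$ bounds the two smaller relative amplitudes. These $\rho$ form geometric sequences, and the number of the other steps is bounded. So the product of the Lipschitz constants is bounded. The total deviation from the reference orbit is thus $O(N\ell^{-3})+o(1)=o(1)$.

The four small waves are governed by Lemma~\ref{lem:transmission}. The directions of $\eta_1,\eta_2$ are close to $\xi_0$, and those of $\eta_2',\eta_3'$ are close to $\xi_+$. Up to an error $\varepsilon_0/20+o(1)$ in each part, their sizes change as follows. The growth adds $0$ to the first pair and $\mu_1$ to the second. The decay adds $-\mu_2$ to the first pair and $0$ to the second. The exchange and the pause add $o(1)$. So all four sizes stay below $-\varepsilon_0/2$, and the induction is complete. After the last layer $\eta_1'=\xi_+$ is dominant, and the other sizes are
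$$
\begin{array}{c|c|c|c}
\eta_1,\ \eta_2,\ \eta_3&\xi_-&\eta_2'&\eta_3'\\\hline
\le-\mu_2+o(1)&\le-c&-\varepsilon_0(1\pm\frac15)&-\varepsilon_0(y\pm\frac15)
\end{array}
$$
where $\pm$ indicates a bound for the error. All the signs have been preserved.

\textit{Step 3. (The next junction)} We continue harmonically up to the height $s_{j+1}$ at which the amplitudes of $\eta_2'$ and $\eta_1'$ have the ratio $-(|\eta_1'|/|\eta_2'|)^2$. This takes a distance $(1\pm\frac14)T$. The size of $\eta_3'$ at that height, relative to $\eta_1'$, is $\varepsilon_0(2-y\pm\frac34)$. It depends continuously on $y$. Hence we can choose $y\in[1,3]$ such that $\eta_1',\eta_2',\eta_3'$ form exactly a multiple of the junction, with $t=k_{j+1}^{-C_*}$. The wave $\xi_-$ has decreased further, and $\eta_1,\eta_2,\eta_3$ have size at most $-\mu_2+4\varepsilon_0<0$. We switch these four waves off by a cut-off function in $S_{s_{j+1}}$.

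We take $E(s)$ comparable to the largest amplitude, and equal to the normalizing factor at layers and junctions. Then $(i)$--$(iv)$ hold. In the original variables a cycle has length $\sim\ell^5L/k$, and $k$ doubles after $\sim1/\theta$ cycles. So each dyadic range of frequencies occupies a length $O(\ell^8k^{-3/5})$. Hence $s_\infty$ is finite, and $s_\infty-s_0<\frac12$ in the original variables if $k_0$ is large.
\end{proof}

\section{The exact solution}\label{sec:exact}

To each layer or junction $\sigma$ we attach a function $\fp_\sigma$. In the variables normalized at $\sigma$, it is $\fp_\kappa$ for a layer, and it is $2r^2h_j'(r^2)$ for the junction $s_j$. The functions $h_j\in C_c^\infty(\tau_*/2,2\tau_*)$ are unknowns. In the original variables the $\fp_\sigma$ have disjoint supports, which accumulate only at $0$.

Near the zeros of $Du$, infinitely many $\fp_\sigma$ are active at the same height. At first we disregard this effect and use
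$$
F^0(s,Q):=\sum_\sigma1_{\{|s-\sigma|<L/3\}}F_{\fp_\sigma}(Q),\qquad\mathcal E(u,h):=\Delta u+F^0(s,Du):D^2u .
$$
If $|D(u-U)|\le k^{-1}E$, then $F^0(s,Du)$ vanishes except in the intervals $I$ of the layers and within distance $C\ell$ of the junctions. So the indicator functions cause no loss of regularity.

Let $\mathcal L(v,h)$ be the following approximate linearization of $\mathcal E$. Near a layer it is the linearization of \eqref{eq:nondiv} at the periodic solution of Section~\ref{sec:layers}, applied to $v$. Near $s_j$ it is $\Delta v+E(s_j)\mathcal Ch_j$. Elsewhere it is $\Delta v$.

\subsection{The linear problem}
As in Carleman's method, we use a convex weight. Its convexity has to be interrupted at the junctions, and this is where Proposition~\ref{prop:control} enters. On $[s_j,s_{j+1}]$ let $\Psi$ be the quadratic polynomial with
$$
\Psi''=\ell^2/L^2,\qquad\Psi(s_i)=\log E(s_i)-(\log k_i)^{3/2}\quad(i=j,j+1).
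$$
Proposition~\ref{prop:approx}$(i)$ gives
\begin{equation}\label{eq:weight}
|\Psi'+1|\le C\ell^7/L\le\delta/4,\qquad-C\ell^{12}\le\Psi-\log E\le-\tfrac12\ell^{3/2}.
\end{equation}
For $s<s_0$ we continue $\Psi$ with slope $-(1-\delta)$. We set
$$
\|g\|:=\sup_\sigma e^{-\Psi(\sigma)}\|g\|_{H^4(S_\sigma)} .
$$
We fix $J\in\mathbb N$ and a cut-off function $\chi_J(s)$ equal to $1$ for $s\le s_J+1$ and to $0$ for $s\ge s_J+2$. All functions are even in $x$, and all estimates are independent of $J$.

\begin{lemma}\label{lem:inverse}
There is a linear map $g\mapsto(v,h_0,\dots,h_J)$, defined for $g$ supported in $\{s_0-\ell\le s\le s_J+2\}$, such that $\mathcal L(v,h)=g$ for $s\le s_J+1$ and
$$
\|v\|_{H^6(S_\sigma)}\le k^Ce^{\Psi(\sigma)}\|g\|,\qquad\|h_j\|_{C^i}\le k^{C_i}e^{-\ell^{3/2}}\|g\| .
$$
\end{lemma}

\begin{proof}
Let $\|g\|\le1$. Suppose first that $g$ is supported in one slab $S_\sigma$, and set $\gamma:=-\Psi'(\sigma)$ (the right derivative, at a junction). For $s$ in the same cycle as $\sigma$,
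\begin{equation}\label{eq:tangent}
\Psi(\sigma)-\gamma(s-\sigma)=\Psi(s)-\frac{\ell^2}{2L^2}(s-\sigma)^2 .
\end{equation}

\textit{Step 1. (Away from the junctions)} Let $\sigma$ be at distance more than $L/5$ from the junctions. If there is no layer within distance $L/5$, we take $v=G_\gamma g$. If there is one, we solve \eqref{eq:lin} with $V_0=G_\gamma[(1+\kappa m\chi(|DU|))g]$, where $U$ now denotes the periodic solution. We do this separately for each of the mutually orthogonal quasi-momenta. In both cases \eqref{eq:green} and Lemma~\ref{lem:linear} give
$$
\|v\|_{H^6(S_s)}\le Ce^{\Psi(\sigma)-\gamma(s-\sigma)} .
$$
We cut off $v$ in $\{L/20\le|s-\sigma|\le L/10\}$. By \eqref{eq:tangent}, the error in the equation has norm at most $e^{-c\ell^2}$.

\textit{Step 2. (Near a junction)} Let the junction be at height $0$, with $E(0)=1$, and let $0\le\sigma\le L/5$. By \eqref{eq:diff},
$$
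(G_\gamma-G_{1-\delta})g=\sum_{\zeta\in\mathcal B}b_\zeta\we_\zeta,\qquad|b_\zeta|\le Ce^{\Psi(\sigma)+\gamma\sigma}\le Ce^{\Psi(0)} .
$$
Take $h$ from Proposition~\ref{prop:control} and set
$$
v:=G_\gamma g-G_{1+\delta}\mathcal Ch=G_{1-\delta}(g-\mathcal Ch).
$$
Then $\Delta v+\mathcal Ch=g$. We use the first expression for $s\ge0$ and the second one for $s\le0$. This gives
$$
\|v\|_{H^6(S_s)}\le Ce^{\Psi(\sigma)-\gamma(s-\sigma)}1_{\{s\ge0\}}+k^Ce^{\Psi(0)-s-\delta|s|}.
$$
For $-L/5\le\sigma<0$ we argue symmetrically, choosing $h$ such that
$$
v:=G_\gamma g-G_{1-\delta}\mathcal Ch=G_{1+\delta}(g-\mathcal Ch).
$$
We cut off $v$ in $\{L/4\le|s|\le L/3\}$, except that we make no cut-off below the first junction. By \eqref{eq:weight} and \eqref{eq:tangent}, the error again has norm at most $e^{-c\ell^2}$.

\textit{Step 3. (Summation)} We split a general $g$ by a partition of unity. Each height is affected by $O(L)$ pieces. We obtain $(v,h)$ with the stated bounds and with $\mathcal L(v,h)=g+\mathcal Kg$, where $\|\chi_J\mathcal Kg\|\le\frac12\|g\|$ if $k_0$ is large. It remains to replace $g$ by $(1+\chi_J\mathcal K)^{-1}g$.
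\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}
We divide the proof into three steps.

\textit{Step 1. (Setting)} Let $\fp^J:=\sum_{\sigma\le s_J}\fp_\sigma$ and $F:=F_{\fp^J}$. We absorb the difference between $F$ and $F^0$ by a second correction, which is controlled only in $H^2$.

For $f\in L^2$ we define $\mathcal Pf$ as follows. We convolve the part of $f$ lying in each cycle (and the part below $s_0$) with the Newtonian kernel, smoothly truncated at radius $1/k$, and we add the results. Then $\Delta\mathcal Pf=f-\mathcal Jf$, where $\mathcal J$ is built in the same way from a mollifier of radius $1/k$. With an absolute constant,
\begin{equation}\label{eq:P}
\sum_{i=0}^2k^{2-i}\|D^i\mathcal Pf\|_{L^2(S_\sigma)}+k^{-4}\|\mathcal Jf\|_{H^4(S_\sigma)}\le C\|f\|_{L^2(\{|s-\sigma|<2\})} .
\end{equation}

Let $I_J:=[s_0-\ell/2,s_J]$. Let $\mathcal X$ be the set of pairs $(g,f)$ such that $g$ is as in Lemma~\ref{lem:inverse}, $f$ is supported in $\{s\in I_J\}$, and
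$$
\|g\|\le1,\qquad\|f\|_{L^2(S_\sigma)}\le e^{\Psi(\sigma)-\ell^2}\quad\text{for all }\ \sigma .
$$
Given $(g,f)\in\mathcal X$, we take $(v,h)$ from Lemma~\ref{lem:inverse} and set
$$
\tilde u:=U+v,\qquad\rho:=\mathcal Pf,\qquad u:=\tilde u+\rho .
$$
If $\kappa_0$ is small and $k_0$ is large, then $\fp^J$ satisfies \eqref{eq:small}, and $|F|\le C\kappa_0$ with an absolute constant. We define
\begin{align*}
g^*&:=\chi_J\big(\mathcal Jf-\mathcal E(\tilde u,h)+\mathcal L(v,h)\big),\\
f^*&:=1_{I_J}\big(F^0(s,D\tilde u):D^2\tilde u-F(Du):D^2u\big).
\end{align*}
At a fixed point of $(g,f)\mapsto(g^*,f^*)$ we have $\mathcal E(\tilde u,h)=\mathcal Jf$ for $s<s_J$. Therefore
\begin{equation}\label{eq:uJ}
\Delta u+1_{I_J}F(Du):D^2u=0\qquad\text{for }\ s<s_J .
\end{equation}

\textit{Step 2. (Fixed point)} We show that the map preserves $\mathcal X$.

First, $\|\mathcal E(U,0)\|\to0$ as $k_0\to\infty$. Indeed, near a layer the error is $O(e^{-M}E)$, and $M\ge\ell^{14}$ beats the lower bound in \eqref{eq:weight}. In $S_{s_j}$ the error is $O(e^{-c\ell^2}E)$, while $e^\Psi\sim e^{-\ell^{3/2}}E$ there. Next, Taylor's formula and Proposition~\ref{prop:approx}$(ii)$, $(iii)$ give
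$$
\|\mathcal E(\tilde u,h)-\mathcal E(U,0)-\mathcal L(v,h)\|_{H^4(S_\sigma)}\le k^C\big(e^{-\ell^{3/2}/2}+e^{-c\ell^2}\big)e^{\Psi(\sigma)} .
$$
Together with \eqref{eq:P}, this yields $\|g^*\|\le1$.

To estimate $f^*$ in a slab $S_\sigma$, we normalize $E(\sigma)=1$ and put $\epsilon:=e^{-L/4}$. Near the slab, $\tilde u$ is bounded in $C^3$ and $F^0$ is uniformly Lipschitz in $Q$. By Proposition~\ref{prop:approx}$(i)$, $F(Q)=F^0(s,Q)$ when $\epsilon\le|Q|\le1/\epsilon$. Moreover, $|Du|>1/\epsilon$ forces $|D\rho|\ge1$. Hence
\begin{equation}\label{eq:fstar}
|f^*|\le C\kappa_0\big(|D^2\rho|+1_{\{|Du|<\epsilon\}}|D^2u|\big)+C'|D\rho|,
\end{equation}
where $C$ is absolute and $C'$ is independent of $k$.

Let $T$ be the truncation at the levels $\pm\epsilon$, and let $\omega(s)$ be a cut-off function equal to $1$ on $S_\sigma$. Set $X:=\|\omega1_{\{|\partial_iu|<\epsilon\}}D\partial_iu\|_{L^2}$. Integrating by parts in the term containing $\tilde u$, we find
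$$
X^2=\int\omega^2D[T(\partial_iu)]\cdot D\partial_i(\tilde u+\rho)\dd z\le k^C\epsilon+X\|\omega D^2\rho\|_{L^2}.
$$
So $X\le k^C\epsilon^{1/2}+\|\omega D^2\rho\|_{L^2}$. Inserting this and \eqref{eq:P} into \eqref{eq:fstar}, and using \eqref{eq:weight}, we obtain
$$
\|f^*\|_{L^2(S_\sigma)}\le(C\kappa_0+C'/k)e^{\Psi(\sigma)-\ell^2}+k^Ce^{-L/8}\le e^{\Psi(\sigma)-\ell^2}.
$$

The set $\mathcal X$ is convex, weakly compact and weakly metrizable in $H^4\times L^2$. The map is weakly continuous. Indeed, $h$ lies in a finite-dimensional space, $F$ is smooth and bounded for fixed $J$, gradients converge strongly by Rellich's theorem, and second derivatives enter linearly. The Schauder--Tychonoff theorem gives a fixed point. We denote the corresponding function $u$ by $u_J$.

\textit{Step 3. (Passage to the limit)} The coefficients of \eqref{eq:uJ} are $O(\kappa_0)$-close to those of the Laplacian. By the Calder\'on--Zygmund inequality and the usual perturbation argument \cite[Chapter 9]{GT}, $u_J\in W^{2,4}_{\rm loc}$ and
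\begin{equation}\label{eq:final}
\|u_J\|_{C^{1,1/4}(S_\sigma)}\le k^CE(\sigma)\qquad\text{for }\ \sigma\le s_J-2 .
\end{equation}
Interpolating with the $H^2$ bound for $\rho$, we get $|D(u_J-U)|\le k^{-1}E$ in this range. By \eqref{eq:below}, $|Du_J|$ lies above the support of $\fp^J$ when $s\le s_0-\ell/2$. So the indicator function in \eqref{eq:uJ} can be dropped. Since $\fp^J$ has compact support in $(0,\infty)$, the chain rule shows that $u_J$ is a weak solution to \eqref{eq:main} in $\{s<s_J\}$ for
$$
\varphi_J'(t):=t\exp\Big(\int_1^t\frac{\fp^J(r)}r\dd r\Big).
$$

We let $J\to\infty$. Along a subsequence every $h_j$ converges in $C^\infty$. Hence $\fp^J\to\fp$ in $C^\infty_{\rm loc}(0,\infty)$, where $\fp$ satisfies \eqref{eq:small}. Since $\varepsilon<1$, $\varphi_J'$ converges locally uniformly on $[0,\infty)$ to the derivative of an $N$-function $\varphi$ associated with $\fp$. By \eqref{eq:final} we may also assume that $u_J\to u$ in $C^1_{\rm loc}(\{s<s_\infty\})$. The limit is a weak solution to \eqref{eq:main}. It is harmonic and nonconstant for $s<s_0-\ell/2$.

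In each cycle $\log E$ decreases by at least $L$, while $\log k$ increases by $O(\theta)$. So \eqref{eq:final} shows that, in the original variables, $u$ and $Du$ tend to zero uniformly as $s\to s_\infty$. We extend $u$ by zero for $s\ge s_\infty$. The extension is of class $C^1$, and its flux $\varphi'(|Du|)Du/|Du|$ is continuous and vanishes on $\{s=s_\infty\}$. Hence it is a weak solution in $\R^3$. Taking $x_3=s-s_\infty$ concludes the proof. \qed

\end{document}
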